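\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\P{{\bf P}}
\def\F{{\bf F}}
\def\Z{{\bf Z}}
\def\h{{\bf h}}
\def\g{{\bf g}}
\def\eps{{\varepsilon}}
\def\FF{{\mathcal F}}
\def\tower{\operatorname{tower}}
\def\Same{{\sf Same}}
\def\Up{{\sf Up}}
\def\Top{{\sf Top}}
\def\Mask{{\sf Mask}}
\def\Data{{\sf Data}}
\def\Val{{\sf Val}}
\def\St{{\sf St}}

\begin{document}

\title{The removal lemma for coloured triangles requires a tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strong regularity lemma implies that if an edge-coloured complete graph has few triangles with forbidden colour patterns, then all of them can be eliminated by recolouring an $\eps$-fraction of the edges. We show that, for one fixed list of forbidden triangles, the bound in this statement is at least a tower of twos of height $c\eps^{-1/2}$. This is a case of a dichotomy for forbidden colourings of a fixed graph $H$: the bound is always polynomial if $H$ is a forest, and a tower can be necessary whenever $H$ contains a cycle. The lower bound also applies to the query complexity of arbitrary testing algorithms, and to forbidden $2\times 2$ submatrices over a finite alphabet.
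\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's regularity lemma approximates any large graph by an object of bounded complexity. In \cite{tao}, Tao recast it as a statement about random variables, and isolated a strong form in which the accuracy of a fine approximation beats the complexity of a coarse one by an arbitrary growth function. A closely related strong form had been introduced by Alon, Fischer, Krivelevich and Szegedy \cite{afks} in order to prove the induced removal lemma. The proofs iterate the growth function, and so lead to bounds of tower type or worse. Gowers \cite{gowers} and Conlon and Fox \cite{cf} showed that this is unavoidable for the regularity lemmas themselves. A basic question is whether it is also unavoidable for the removal lemmas that they were designed to prove.

In the language of \cite{tao}, the first interesting removal lemma of this kind reads as follows. Let $x_1,x_2,x_3$ be independent random variables, and let $Y_{12},Y_{23},Y_{31}$ take values in a fixed finite set, with $Y_{ij}$ determined by $(x_i,x_j)$. If the triple $(Y_{12},Y_{23},Y_{31})$ obeys a given constraint with probability at least $1-\delta$, then each $Y_{ij}$ can be modified with probability at most $\eps$, remaining a function of $(x_i,x_j)$, so that the constraint holds almost surely. Here $\delta>0$ depends only on $\eps$ and the constraint. In graph theory terms, this is the removal lemma for forbidden \emph{coloured triangles}. It follows from the method of \cite{afks}; see \cite{at} for a much more general statement. The ordinary triangle removal lemma of Ruzsa and Szemer\'edi \cite{rs} is the case in which the $Y_{ij}$ are Boolean and only $(1,1,1)$ is forbidden.

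The known bounds for removal lemmas are very far apart. For ordinary subgraphs, Fox \cite{fox} bounded $1/\delta$ by a tower of height $O(\log \frac1\eps)$. For induced subgraphs, Conlon and Fox \cite{cf} obtained a tower of height $\eps^{-O(1)}$. Much is known about which single patterns admit polynomial bounds \cite{alon,as-induced,gish,lfz}, and infinite families of patterns can require arbitrarily large bounds \cite{as-monotone}. But to our knowledge, all published superpolynomial lower bounds for a fixed finite family come from variants of Behrend's construction \cite{behrend}, and are only quasi-polynomial.\footnote{Tower-type lower bounds are known for some other applications of regularity, notably Roth's theorem with popular differences \cite{fpz}.}

In this paper we show that towers are necessary already for coloured triangles. More generally, we determine which underlying graphs can carry such behaviour: every graph containing a cycle can, while forests always give polynomial bounds (Theorem \ref{main}). Our tower has height $c\eps^{-1/2}$, so in particular Fox's bound does not extend to coloured triangles. We stress that we do not improve the bounds for the ordinary triangle removal lemma. Our constraints use a large (but fixed) number of colours, and it is essential that repairing one triangle can spoil another.

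Let us describe the idea informally. The colour of an edge will be a list of true statements about its two endpoints. The constraints are rules of inference: if certain statements are listed on the sides of a triangle, then a certain further statement must be listed as well. In addition one statement $\bot$, which is true for extremely few pairs, is prohibited. To get rid of $\bot$ one must erase some of the premises from which it follows, then some of their premises, and so on. We arrange that this cascade cannot stop before it has reached many edges.

Each vertex carries a sequence of strings, each roughly exponentially longer than the one before, and $\bot$ asserts that two very long strings are equal. The main task is to deduce statements about long strings from statements about short ones. Two long strings can be compared by an automaton which reads them one letter at a time, and the state of the automaton fits in the colour of an edge. The current \emph{position} does not fit. Nor can it be stored in a vertex, since it would be cheap to erase everything at all the vertices storing one particular position. We therefore let a pair of vertices determine a position jointly, one vertex supplying a hash function and the other its argument. If each vertex of a cycle knows all the hash functions except its own, then the edges can confirm that their positions are consistent, although no vertex knows its position.

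The tools we borrow are from complexity theory. They are Barrington's theorem \cite{barrington}, multilinear extensions and self-correction \cite{bfl,blr}, and pairwise independent hashing. The arrangement of the hash functions is modelled on the number-on-the-forehead protocols of \cite{cfl}.

\section{A relational formulation}

We first state the main result in terms of graphs, and then reduce its lower bound to a statement about rules of inference. We write $[r] := \{1,\ldots,r\}$, and set $\tower(0) := 1$ and $\tower(s+1) := 2^{\tower(s)}$. Random elements of finite sets are uniform and independent unless otherwise stated. From Section \ref{construction} until the end of Section \ref{persist}, implied constants in the $O()$ notation depend only on the cycle length $k$.

\begin{definition}[Patterns]
Let $H$ be a graph with $|H|$ vertices. An \emph{$H$-pattern} is a colouring of the edges of $H$ by $[r]$. A \emph{copy} of it in an edge-colouring of $K_n$ by $[r]$ is an injection from the vertices of $H$ to $[n]$ which preserves the colour of every edge of $H$. If $\FF$ is a set of $H$-patterns, a colouring is \emph{$\FF$-free} if it has no copy of a pattern in $\FF$. It is \emph{$\eps$-far} from $\FF$-free if it cannot be made $\FF$-free by recolouring fewer than $\eps n^2$ edges with colours from $[r]$.
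\end{definition}

\begin{theorem}[Dichotomy for coloured removal lemmas]\label{main}
Let $H$ be a graph. In both statements below, $n$ is sufficiently large depending on $\eps,H,r$.
\begin{itemize}
\item (Forests) Suppose that $H$ is a forest. Then for every $r$ there is $c>0$ such that, for every set $\FF$ of $H$-patterns and every $0<\eps<1$, every colouring of $K_n$ which is $\eps$-far from $\FF$-free has at least $c\eps^{2|H|}n^{|H|}$ copies of patterns in $\FF$.
\item (Cycles) Suppose that $H$ contains a cycle. Then there are $r$, a set $\FF$ of $H$-patterns, and $c>0$ such that the following holds for every $0<\eps<c$, with $J := \tower(\lfloor c\eps^{-1/2}\rfloor)$. Some colouring of $K_n$ is $\eps$-far from $\FF$-free, but has at most $n^{|H|}/J$ copies of patterns in $\FF$. Moreover, any randomized algorithm which queries colours of edges, and distinguishes $\FF$-free colourings from $\eps$-far ones with probability at least $2/3$, needs at least $J$ queries.
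\end{itemize}
\end{theorem}

The algorithm may be adaptive and may have two-sided error. The case of forests is elementary, and is left to Section \ref{forests}.

\begin{definition}[Structures and rules]
Let $\Sigma$ be a finite set of \emph{symbols}. A \emph{structure} on a finite set $\Omega$ is a map $A:\Omega\times\Omega\to 2^\Sigma$. The \emph{statement} $T(x,y)$ \emph{holds} in $A$ if $T\in A(x,y)$. A \emph{rule} says that a finite list of statements (the premises) implies another statement (the conclusion). We allow two sorts.
\begin{itemize}
\item In a \emph{pair rule} there is at least one premise, and the premises and conclusion all concern the same ordered pair of variables $(x,y)$.
\item A \emph{$k$-cycle rule} has variables $v_i$ for $i\in\Z/k\Z$. Its premises concern pairs $(v_i,v_{i\pm1})$, and its conclusion concerns $(v_0,v_{k-1})$. For each $1\le i\le k-1$, some premise concerns $(v_{i-1},v_i)$ or $(v_i,v_{i-1})$.
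\end{itemize}
A structure \emph{obeys} a rule if the implication is true for all values of the variables in $\Omega$, distinct or not.
\end{definition}

\begin{theorem}[A rare statement which cannot be erased]\label{rel}
Let $k\ge3$. There are a finite set $\Sigma$ containing a symbol $\bot$, a finite set of pair rules and $k$-cycle rules, and $\kappa>0$, such that for every $s\ge1$ some structure $A$ on a finite set $\Omega$ obeys the rules and has the following properties.
\begin{itemize}
\item (Rarity) For random $x,y\in\Omega$, we have $\P(\bot\in A(x,y))\le 1/\tower(s)$.
\item (Persistence) Suppose that a structure $B$ on $\Omega$ obeys the rules, that $B(x,y)\subseteq A(x,y)$ for all $x,y$, and that
\begin{equation}\label{close}
\P\bigl(B(x,y)\ne A(x,y)\bigr)\le \kappa/(s+1)^2.
\end{equation}
Then $\bot$ holds in $B$ for some pair.
\end{itemize}
\end{theorem}

The point is that the symbols and rules do not depend on $s$. This theorem is proved in the next two sections.

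\begin{proof}[Proof of the second part of Theorem \ref{main} assuming Theorem \ref{rel}]
Fix a cycle in $H$, of length $k$, and label its vertices in order by $\Z/k\Z$. The colours are the triples $(i,S,S')$ with $i\in\Z/k\Z$ and $S,S'\subseteq\Sigma$, together with one blank colour.

Given a sequence $(w_i)_{i\in\Z/k\Z}$ of distinct vertices in a coloured complete graph, we \emph{read} statements from it as follows. If the edge $w_iw_{i+1}$ has a colour $(i,S,S')$ whose first entry is $i$, we read the symbols of $S$ on $(w_i,w_{i+1})$ and those of $S'$ on $(w_{i+1},w_i)$. Otherwise we read nothing on this edge. Call the sequence \emph{illegal} if we read $\bot$ somewhere, or if the statements read violate a rule. Here a pair rule may be placed on any edge of the cycle, and a cycle rule may be placed around the cycle in any of the $2k$ ways. Let $\FF$ consist of the $H$-patterns in which the labelled cycle is illegal.

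Let $s$ be the largest integer with $8k^2\eps\le\kappa/(s+1)^2$, let $A$ be given by Theorem \ref{rel}, and put $\delta := 1/\tower(s)$. Give each vertex of $K_n$ a \emph{type} $(i,x)\in\Z/k\Z\times\Omega$, and call $i$ its \emph{part}. An edge between types $(i,x)$ and $(i+1,y)$ receives the colour $(i,A(x,y),A(y,x))$, and all other edges are blank.

In such a colouring no sequence violates a rule. This is clear for pair rules. If the premises of a cycle rule are read, then for $k-1\ge2$ consecutive values of $i$ the edge $w_iw_{i+1}$ joins the parts $i$ and $i+1$. This forces every $w_i$ to lie in part $i$, so the statements read are exactly those of $A$, and the conclusion is read too. Thus every illegal sequence uses an edge whose colour mentions $\bot$.

Suppose that the types are \emph{balanced}, in the sense that each occurs between $n/(2k|\Omega|)$ and $2n/(k|\Omega|)$ times. Then at most $4\delta n^2$ edges mention $\bot$, so there are at most $8k\delta n^{|H|}$ copies of patterns in $\FF$.

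Now suppose that this colouring can be made $\FF$-free by changing fewer than $\eps n^2$ edges. Choose a random representative $w_{i,x}$ of each type. Let $B(x,y)$ be the set of those $T\in A(x,y)$ which, in the new colouring, are read on both $(w_{i,x},w_{i+1,y})$ and $(w_{i,x},w_{i-1,y})$ for every $i$, each representative being placed according to its part. Then $\bot$ holds nowhere in $B$. Also $B$ obeys the rules. For instance, if the premises of a cycle rule hold in $B$ at $v_0,\ldots,v_{k-1}$, then the conclusion holds in $A$, and it is read in all the required places because the sequences formed by the vertices $w_{i+t,v_t}$, or by the vertices $w_{i-t,v_t}$, are legal.

A changed edge joins two representatives with probability at most $(2k|\Omega|/n)^2$, and it then affects at most two ordered pairs in $\Omega$. So for some choice of representatives, $B$ differs from $A$ on a proportion at most $8k^2\eps$ of the pairs. This contradicts persistence. Hence every balanced colouring is $\eps$-far from $\FF$-free.

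For the bound on queries we compare a graph with a blow-up of a random sample of itself, in the spirit of \cite{as-induced}. In the first experiment the $n$ types are independent and uniform. For large $n$ they are balanced with probability at least $0.99$. In the second experiment we draw a list of $t := \lfloor\delta^{-1/3}\rfloor$ independent types, and each vertex copies a random entry of the list. With probability at least $1-t^2\delta\ge0.99$, no edge mentions $\bot$ and the colouring is $\FF$-free. An algorithm making $q$ queries examines at most $2q$ vertices. The experiments can be coupled to give the same answers unless two of these vertices copy the same entry, which has probability at most $2q^2/t$. So a successful algorithm has $q\ge\sqrt t/3$. Both claims follow on taking $c$ small enough.
\end{proof}

\begin{remark}
When $k=4$, the proof only uses edges between the even parts and the odd parts, which we may regard as rows and columns. So there is a fixed alphabet and a fixed list of forbidden $2\times2$ submatrices, closed under swapping rows and swapping columns, for which matrix removal requires a tower of height $c\eps^{-1/2}$. For binary matrices the corresponding bounds are polynomial \cite{afn}. For larger alphabets a superpolynomial lower bound was given in \cite{fr}.
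\end{remark}

\section{The construction}\label{construction}

Fix $k\ge3$. We need two ingredients: a code from which erased entries can be recovered by three-term deductions, and an automaton which compares strings.

For an integer $m\ge2$, let $q$ be the least power of two with $q\ge2m$. The set of \emph{positions} is $P := \F_q^m\times\F_q$, which we also regard as a vector space over $\F_2$. Put $N := |P|$ and $L := 2^m-1$. Fix $\lambda_*\in\F_q$ whose trace to $\F_2$ is $1$. For $0\le l\le L$, let $p_l := (\xi,\lambda_*)$, where $\xi\in\{0,1\}^m$ is the binary expansion of $l$.

Three positions $(\xi^{(t)},\lambda^{(t)})$, $t=1,2,3$, form a \emph{check} if there is $i\in[m]$ such that the $\xi^{(t)}$ agree outside coordinate $i$, and
$$\sum_t\lambda^{(t)}=\sum_t\lambda^{(t)}\xi^{(t)}_i=0.$$

\begin{lemma}[A code with three-term checks]\label{code}
The following hold.
\begin{itemize}
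\item (Encoding) If $\gamma_0,\ldots,\gamma_L$ lie in a finite $\F_2$-vector space $\Gamma$, then there is $W:P\to\Gamma$ with $W(p_l)=\gamma_l$ for all $l$, whose values on any check sum to zero.
\item (Decoding) Let $K\subseteq P$ have density greater than $3/4$. If $p''\in K$ whenever $(p,p',p'')$ is a check with $p,p'\in K$, then $K=P$.
\end{itemize}
\end{lemma}

\begin{proof}
For encoding we may take $\Gamma=\F_2$. Let $\phi:\F_q^m\to\F_q$ be the polynomial of degree at most one in each variable which takes the prescribed values on $\{0,1\}^m$. Set $W(\xi,\lambda) := \operatorname{Tr}(\lambda\phi(\xi))$. This works because $\phi$ is affine on each axis-parallel line.

For decoding, let $V$ be the set of $\xi$ with $\{\xi\}\times\F_q\subseteq K$. For each $\xi$, the set of $\lambda$ with $(\xi,\lambda)\in K$ is closed under addition, so it is everything once it has density greater than $1/2$. Hence $V$ has density greater than $1/2\ge m/q$. If $V$ contains two distinct points of an axis-parallel line then it contains the line, since the two equations defining a check can be solved for $\lambda^{(1)},\lambda^{(2)}$.

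Any subset of $\F_q^m$ with this closure property and density greater than $m/q$ is everything. This is trivial for $m=0$. For $m\ge1$, at least two of the $q$ slices obtained by fixing the last coordinate have density greater than $(m-1)/q$. They are full by induction, and the closure property fills the other slices.
\end{proof}

\begin{definition}[Masks]
Let $C$ be an $\F_2$-vector space of size $N^5$, whose elements we call \emph{points}. A \emph{hash} is an $\F_2$-affine map from $C$ to $P\times P$. A \emph{mask} is a tuple $\mu=(h_1,\ldots,h_k;c)$ of $k$ hashes and one point; we say that $h_a$ occupies \emph{slot} $a$. Let $M(m)$ be the set of masks.

For two masks $\mu=(h_1,\ldots,h_k;c)$ and $\mu'=(h'_1,\ldots,h'_k;c')$, and slots $a,b\in[k]$, write $(\pi^1,\pi^2) := h_a(c')$ and $(\tau^1,\tau^2) := h'_b(c)$. The \emph{basic relations} $\rho(\mu,\mu')$ are the following, for all $a,b\in[k]$ and $t,t'\in\{1,2\}$:
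\begin{itemize}
\item $\mu=\mu'$; \quad $c=c'$; \quad $h_a=h'_a$; \quad $\pi^t=\tau^{t'}$;
\item $(\pi^1,\pi^2,\tau^1)$ is a check;
\item $\pi^1=p_0$; \quad $\pi^1=p_L$; \quad $(\pi^1,\tau^1)=(p_l,p_{l+1})$ for some $l<L$.
\end{itemize}
\end{definition}

This list has a length independent of $m$, and we use the same names $\rho$ for all $m$.

We recall Barrington's theorem \cite{barrington}. Suppose that a Boolean function is computed by a circuit of depth $d$ with AND, OR and NOT gates of fan-in at most two. Then there is a sequence of at most $4^d$ instructions, each choosing one of two elements of the symmetric group $S_5$ according to one input bit, such that the product of the chosen elements is the identity exactly when the function vanishes.

\begin{lemma}[One automaton for all scales]\label{auto}
There are a finite $\F_2$-vector space $\Gamma$, a finite set $Q$ of states, an initial state $\sigma_0$, a map $\theta:Q\times\Gamma^2\to Q$, a set of \emph{matched} states, sets $Q_\rho\subseteq Q$, and a constant $D\ge1$, all depending only on $k$, with the following property. For every $m\ge2$ and every integer $L'\ge m^D$ there are maps $\gamma_0,\ldots,\gamma_{L'-1}:M(m)\to\Gamma$ such that the states
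$$\sigma_0(u,u') := \sigma_0,\qquad \sigma_{l+1}(u,u') := \theta\bigl(\sigma_l(u,u'),\gamma_l(u),\gamma_l(u')\bigr)$$
obey, for all $u,u'\in M(m)$:
\begin{itemize}
\item (Prefixes) $\sigma_l(u,u')$ is matched if and only if $\gamma_i(u)=\gamma_i(u')$ for all $i<l$.
\item (Output) $\sigma_{L'}(u,u')\in Q_\rho$ if and only if $\rho(u,u')$ holds.
\end{itemize}
\end{lemma}

\begin{proof}
Write a mask as a string of $m^{O(1)}$ bits, each hash being given by a matrix and a vector. Every basic relation has circuits of depth $O(\log m)$. Indeed this depth suffices to evaluate an affine map over $\F_2$, to compare two strings, and to add one to a binary number. For each $i$, the two equations in the definition of a check involve only $O(\log m)$ bits, and any function of that many bits has depth $O(\log m)$.

Barrington's theorem therefore gives, for each $\rho$, a sequence of at most $m^D$ instructions. Pad it to length $L'$ with trivial instructions. The element chosen at step $l$ can be written as $\alpha^\rho_l(u)\beta^\rho_l(u')$, where one factor is always the identity. Let $\gamma_l(u)$ encode in binary the list of all $\alpha^\rho_l(u)$ and $\beta^\rho_l(u)$. A state records the running product for each $\rho$, together with one bit saying whether the two inputs have agreed so far.
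\end{proof}

We now build the structure. Let $m_0$ be a large constant depending on $k$, and put
$$m_{j+1} := \lfloor(2^{m_j}-1)^{1/D}\rfloor.$$
If $m_0$ is large then the $m_j$ increase and $m_{j+1}\ge2^{m_j/2D}$, whence $m_j/4D\ge\tower(j)$ by induction. Write $P_j,N_j,L_j,M_j$ for the objects $P,N,L,M(m)$ with $m=m_j$. As $L_j\ge m_{j+1}^D$, Lemma \ref{auto} gives each $u\in M_{j+1}$ a word $\gamma_0(u),\ldots,\gamma_{L_j-1}(u)$. Append a zero, and let $W_u:P_j\to\Gamma$ be the encoding of this word from Lemma \ref{code}. Thus masks at one scale are long enough to address the entries of masks at the next scale.

Set
$$\Omega := \{0,\ldots,s\}\times M_0\times\cdots\times M_{s+1}.$$
We write $x=(\ell(x),x_0,\ldots,x_{s+1})$, call $\ell(x)$ the \emph{level} of $x$, and let $\Omega_j$ be the set of elements of level $j$. A statement about $(x,y)$ always refers to the scale $j := \ell(y)$ of its \emph{second} entry. For a slot $a$, let $(\pi^1,\pi^2)$ be the value of the hash in slot $a$ of $x_j$ at the point of $y_j$. The symbols, and the structure $A$, are defined by the following table, where $\rho$ is a basic relation, $a\in[k]$, $t\in\{1,2\}$, $\gamma\in\Gamma$ and $\sigma\in Q$.
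$$
\begin{array}{ll}
\text{Statement} & \text{holds in $A$ when}\\ \hline
\Same(x,y) & \ell(x)=j\\
\Up(x,y) & \ell(x)=j+1\\
\Top(x,y) & j=s\\
\Mask_\rho(x,y) & \rho(x_j,y_j)\\
\Data_\rho(x,y) & \rho(x_{j+1},y_{j+1})\\
\Val_{a,t,\gamma}(x,y) & W_{x_{j+1}}(\pi^t)=\gamma\\
\St_{a,\sigma}(x,y) & \pi^1=p_l \text{ and } \sigma_l(x_{j+1},y_{j+1})=\sigma \text{ for some } l\le L_j\\
\bot(x,y) & j=s \text{ and } x_s=y_s
\end{array}
$$
We write $\Mask_=$ and $\Data_=$ when $\rho$ is equality of masks. Rarity is immediate, as $|M_s|\ge m_s\ge\tower(s)$.

It remains to list the rules, and to check that $A$ obeys them. There are two families of pair rules, both clearly obeyed.
\begin{itemize}
\item[(P1)] The $\Mask$ statement about $(x,y)$ saying that $\pi^1=p_0$ for the slot $a$ implies $\St_{a,\sigma_0}(x,y)$.
\item[(P2)] $\Top(x,y)$ and $\Mask_=(x,y)$ imply $\bot(x,y)$.
\end{itemize}

In the cycle rules we write $x := v_0$, $z := v_{k-2}$ and $y := v_{k-1}$. We call the pairs $(v_{i+1},v_i)$ with $1\le i\le k-2$ the \emph{links}. The reader may wish to keep in mind the case $k=3$, in which $v_1=z$ and the only link is $(y,z)$.

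The \emph{substitution rules} deduce $T(x,y)$ from $T(x,v_1)$ in the following cases.
\begin{itemize}
\item[(S1)] $T$ is $\Same$, $\Up$ or $\Top$, and every link carries $\Same$.
\item[(S2)] $T=\Mask_\rho$, and every link carries $\Same$ and $\Mask_=$.
\item[(S3)] $T=\Val_{a,t,\gamma}$, and every link carries $\Same$ and $\Mask_{c=c'}$.
\item[(S4)] $T=\Data_\rho$, and every link carries $\Same$ and $\Data_=$.
\end{itemize}
In the two \emph{transfer rules}, every link other than $(y,z)$ is assumed to carry $\Same$ and $\Data_=$.
\begin{itemize}
\item[(T1)] $\Data_=(x,v_1)$, $\Same(y,z)$ and $\Data_\rho(z,y)$ imply $\Data_\rho(x,y)$.
\item[(T2)] $\Data_\rho(x,v_1)$, $\Up(y,z)$ and $\Data_=(y,z)$ imply $\Mask_\rho(x,y)$.
\end{itemize}
All of these just substitute equals for equals, so $A$ obeys them. The rule (T2) is the one which passes from a scale to the next.

Finally, let $a_0,\ldots,a_{k-1}$ be an ordering of $[k]$. We say that $v_0,\ldots,v_{k-1}$ is a \emph{relay} for this ordering if the following three conditions hold.
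\begin{itemize}
\item[(i)] The elements $v_1,\ldots,v_{k-1}$ have a common level $j$.
\item[(ii)] For each $i\in\Z/k\Z$, the masks of $v_i$ and $v_{i+1}$ at scale $j$ have the same hashes in all slots other than $a_i$ and $a_{i+1}$.
\end{itemize}
By (ii), going round the cycle the long way, all the elements other than $v_i$ have the same hash in slot $a_i$. Let $\pi_i=(\pi_i^1,\pi_i^2)$ be its value at the point of $v_i$.
\begin{itemize}
\item[(iii)] We have $\pi_1=\cdots=\pi_{k-2}$.
\end{itemize}
Both $\pi_i$ and $\pi_{i+1}$ are computed from the two masks of the link $(v_{i+1},v_i)$, as the pairs $\pi,\tau$ in the definition of the basic relations. So being a relay is a conjunction of $\Same$ and $\Mask$ statements about the links and the pairs $(x,v_1)$, $(x,y)$. Each condition on $\pi_{k-2},\pi_{k-1}$ below is likewise a $\Mask$ statement about $(y,z)$.

The \emph{relay rules} have the premise that $v_0,\ldots,v_{k-1}$ is a relay, and the following further premises and conclusions. We say that \emph{the links are matched} if each link $(v_{i+1},v_i)$ carries $\St_{a_i,\sigma'}$ for some matched state $\sigma'$; formally there is one rule for each choice of these states.
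\begin{itemize}
\item[(R1)] If $\pi_{k-2}^t=\pi_{k-1}^{t'}$, then $\Val_{a_1,t,\gamma}(x,v_1)$ implies $\Val_{a_{k-1},t',\gamma}(x,y)$.
\item[(R2)] If $(\pi^1_{k-2},\pi^2_{k-2},\pi^1_{k-1})$ is a check, then $\Val_{a_1,1,\gamma}(x,v_1)$ and $\Val_{a_1,2,\gamma'}(x,v_1)$ imply $\Val_{a_{k-1},1,\gamma+\gamma'}(x,y)$.
\item[(R3)] If $(\pi^1_{k-2},\pi^1_{k-1})=(p_l,p_{l+1})$ for some $l$, and the links are matched, then $\St_{a_1,\sigma}(x,v_1)$, $\Val_{a_1,1,\gamma}(x,v_1)$ and $\Val_{a_{k-2},1,\gamma'}(y,z)$ imply $\St_{a_{k-1},\theta(\sigma,\gamma,\gamma')}(x,y)$.
\item[(R4)] If $\pi^1_{k-2}=p_L$, the links are matched, and $\sigma\in Q_\rho$, then $\St_{a_1,\sigma}(x,v_1)$ implies $\Data_\rho(x,y)$.
\end{itemize}
The structure $A$ obeys (R1) by (iii), and (R2) by (iii) and Lemma \ref{code}. For the other two, suppose that $\pi^1_1=\cdots=\pi^1_{k-2}=p_l$ and that the links are matched. Then the words of $v_1,\ldots,v_{k-1}$ at scale $j+1$ have the same first $l$ letters. Hence $\St_{a_1,\sigma}(x,v_1)$ gives $\sigma_l(x_{j+1},y_{j+1})=\sigma$. This proves (R4). In (R3) the two $\Val$ premises say that $\gamma=\gamma_l(x_{j+1})$ and $\gamma'=\gamma_l(y_{j+1})$, so $\theta(\sigma,\gamma,\gamma')=\sigma_{l+1}(x_{j+1},y_{j+1})$, as required.

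\section{Proof of Theorem \ref{rel}}\label{persist}

Only persistence remains to be shown. Put
$$\eta := \frac1{30k|M_0|},\qquad \kappa := \eta^2,$$
and let $B$ be as in the theorem. We call a statement \emph{true} if it holds in $A$, and say that it \emph{survives} if it holds in $B$. A pair $(x,y)$ is \emph{damaged} if $B(x,y)\ne A(x,y)$.

Call $x$ \emph{clean} if, for every $j$, the pair $(x,y)$ is damaged for at most a proportion $\eta$ of the $y\in\Omega_j$. Let $\nu_j$ be the proportion of $\Omega_j$ which is not clean. A random pair is damaged with probability at least $\eta\sum_j\nu_j/(s+1)^2$, so \eqref{close} gives
\begin{equation}\label{nu}
\sum_{j=0}^s\nu_j\le\eta\le2^{-m_0}.
\end{equation}

\begin{lemma}[The bottom scale]\label{base}
Let $x,y$ be clean, and possibly equal. Then every true $\Same$, $\Up$ or $\Top$ statement about $(x,y)$ survives. If $\ell(y)=0$, so does every true $\Mask$ statement.
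\end{lemma}

\begin{proof}
For the first claim, choose $v_1,\ldots,v_{k-2}$ at random from $\Omega_{\ell(y)}$. For the second, choose them from $\{z\in\Omega_0:z_0=y_0\}$. In either case each of them fails to be clean with probability at most $\eta|M_0|$. For each link, and for $(x,v_1)$, the probability that the pair is damaged while its first entry is clean is also at most $\eta|M_0|$. Since $2k\eta|M_0|<1$, there is a choice for which none of these pairs is damaged. Now apply (S1) or (S2).
\end{proof}

We shall climb through the scales, discarding a few elements at each one. We construct exceptional sets $E_i\subseteq M_i$ and $E_i'\subseteq M_i\times M_{i+1}$ for $0\le i<s$, whose densities $e_i,e'_i$ obey
\begin{equation}\label{dens}
e_i'=O(\nu_i+1/N_i),\qquad e_i=O(e'_{i-1}),
\end{equation}
with the convention $e'_{-1}=0$. Call $x\in\Omega$ \emph{$j$-sound} if it is clean, and $x_i\notin E_i$ and $(x_i,x_{i+1})\notin E'_i$ for all $i<j$. We shall prove the following by induction on $j$:
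\begin{itemize}
\item[$(*_j)$] If $x\in\Omega$ and $y\in\Omega_j$ are $j$-sound, then every true $\Mask$ statement about $(x,y)$ survives.
\end{itemize}

The reason for using two exceptional sets is that $e_i$ does not feed back into the bounds \eqref{dens}, so the implied constants do not compound from one scale to the next. Since $N_i\ge2^{m_i}\ge2^{m_0+i}$, we see from \eqref{nu} that once \eqref{dens} is known for $i<j$, we have
\begin{equation}\label{total}
\nu_j+\sum_{i<j}(e_i+e'_i)=O(2^{-m_0})\le\frac1{30},
\end{equation}
provided that $m_0$ is large enough. In particular at least $29/30$ of $\Omega_j$ is $j$-sound.

The theorem follows from $(*_s)$. Indeed, take any $s$-sound $y\in\Omega_s$. Then $\Mask_=(y,y)$ survives by $(*_s)$, and $\Top(y,y)$ survives by Lemma \ref{base}, so $\bot(y,y)$ survives by (P2).

The claim $(*_0)$ is part of Lemma \ref{base}. For the rest of this section, fix $0\le j<s$, and assume that the exceptional sets have been constructed for $i<j$ and that $(*_j)$ holds. Hashes, points and positions are now those of scale $j$.

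\begin{definition}[Pools and guides]
A \emph{pool} is a $k$-tuple of hashes $\h=(h_1,\ldots,h_k)$. An element $x\in\Omega$ has \emph{kind} $a$ in $\h$ if the hashes of $x_j$ agree with $\h$ outside slot $a$. For $u\in M_{j+1}$, a \emph{$u$-guide} is a $j$-sound $y\in\Omega_j$ with $y_{j+1}=u$. Let $S(\h,a,u)$ be the set of points of the $u$-guides of kind $a$ in $\h$. The pool is \emph{$u$-good} if, for every $a\in[k]$, this set has density at least $9/10$ and is mapped by $h_a$ onto $P_j\times P_j$.
\end{definition}

The essential feature of this definition is that $S(\h,a,u)$ does not depend on $h_a$. This will show that most pools are good. First we show that a good pool allows the whole computation to be carried out.

\begin{lemma}[Computing in a good pool]\label{pool}
Let $\h$ be $u$-good. Let $x\in\Omega$ be $j$-sound and of kind $a$, and let $y$ be a $u$-guide of kind $b\ne a$. Then all true statements $\Val_{b,t,\gamma}(x,y)$, $\St_{b,\sigma}(x,y)$ and $\Data_\rho(x,y)$ survive. So does $\Data_=(y,y)$.
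\end{lemma}

\begin{proof}
In this proof a guide means a $u$-guide together with a kind $b$ that it has in $\h$. Its \emph{address} is the value of $h_b$ at its point. By goodness, there are guides of every kind with every address.

We shall repeatedly use the following observation. Given $x,y$ as in the lemma and a guide $v_1$ of a third kind, choose guides $v_2,\ldots,v_{k-2}$ of the remaining kinds with the same address as $v_1$. Then $x,v_1,\ldots,v_{k-2},y$ is a relay for the ordering given by the kinds, and $\pi_i$ is the address of $v_i$ for $i\ge1$. All the true $\Same$ and $\Mask$ premises of the relay rules survive, by Lemma \ref{base} and $(*_j)$.

\emph{Step 1: values.} Fix $x$ and $a$. Consider a guide $y$ of kind $b\ne a$ and an index $t$, and let $p$ be entry $t$ of the address of $y$. Say that $(y,t)$ \emph{reveals} $p$ if the true statement $\Val_{b,t,\gamma}(x,y)$ survives. Let $K$ be the set of positions which are revealed by some $(y,t)$.

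If $p$ is revealed by a guide of kind $b$, then by (R1) it is revealed wherever it occurs in the address of a guide of kind $b'\notin\{a,b\}$. Such an occurrence exists because $k\ge3$, so a second application of (R1) gives the same for kind $b$. Thus a position in $K$ is revealed at all its occurrences in guides of kinds other than $a$. It therefore suffices to show that $K=P_j$.

Let $(p,p',p'')$ be a check with $p,p'\in K$. Choose a guide $v_1$ with address $(p,p')$ and a guide $y$ whose address begins with $p''$, of distinct kinds other than $a$. Then (R2) shows that $p''\in K$.

Next fix $b\ne a$. For at least $9/10$ of the $w\in\Omega_j$, the element $w$ is $j$-sound and $(x,w)$ is undamaged. The points of these $w$ form a set of density at least $9/10$, which meets $S(\h,b,u)$ in a set $S$ of density at least $4/5$. For $c\in S$, take such a $w$ and a guide $y$ of kind $b$, both with point $c$. Apply (S3) with $v_1=\cdots=v_{k-2}=w$; the premises on the links survive by Lemma \ref{base} and $(*_j)$. This shows that the first entry of $h_b(c)$ lies in $K$. Since $h_b$ is affine and surjective, all its fibres have the same size, and so $K$ has density at least $4/5$. By Lemma \ref{code}, $K=P_j$.

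\emph{Step 2: states.} A statement $\St_{b,\sigma}(x,y)$ can only be true if the address of $y$ begins with some $p_l$. We induct on $l$, for all $x,a,y,b$ simultaneously. The case $l=0$ follows from (P1) and $(*_j)$.

If the address of $y$ begins with $p_{l+1}$, form a relay in which the address of $v_1$ begins with $p_l$. The induction hypothesis applies to $(x,v_1)$. It also applies to every link, because guides are $j$-sound. The states on the links are matched, since all guides have the same mask $u$ at scale $j+1$. The required $\Val$ statements about $(x,v_1)$ and $(y,z)$ survive by Step 1. Now (R3) completes the induction.

\emph{Step 3: output.} Form a relay in which the address of $v_1$ begins with $p_{L_j}$. If $\Data_\rho(x,y)$ is true then $\sigma_{L_j}(x_{j+1},u)\in Q_\rho$, so it survives by Step 2 and (R4). Finally, choose guides $v_1,\ldots,v_{k-2}$ of distinct kinds other than $b$. By what we have just shown, (S4) applies with $v_0=v_{k-1}=y$, and gives $\Data_=(y,y)$.
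\end{proof}

Two given elements will not usually have kinds in a common pool. We join them by changing one slot at a time. If $\mu\in M_j$ has hashes $h_1,\ldots,h_k$ and $\g=(g_1,\ldots,g_k)$ is a pool, the \emph{hybrids} of $\mu$ and $\g$ are the pools
$$\h^{(i)} := (g_1,\ldots,g_i,h_{i+1},\ldots,h_k),\qquad 1\le i\le k.$$
Call $(\mu,u)\in M_j\times M_{j+1}$ \emph{successful} if, for more than half of all $\g$, all $k$ hybrids are $u$-good.

\begin{lemma}[Passing to the next scale]\label{up}
Let $x\in\Omega$ and $y\in\Omega_{j+1}$ be $j$-sound, and suppose that $(x_j,x_{j+1})$ and $(y_j,y_{j+1})$ are successful. Then every true statement $\Mask_\rho(x,y)$ survives.
\end{lemma}

\begin{proof}
Put $u := x_{j+1}$ and $u' := y_{j+1}$, so that $\rho(u,u')$ holds. Choose $\g$ which works for both $(x_j,u)$ and $(y_j,u')$, and let $\h^{(i)}$ be the hybrids of $x_j$ and $\g$.

Put $x^{(0)} := x$, which has kind $1$ in $\h^{(1)}$. For $1\le i<k$, let $x^{(i)}$ be a $u$-guide of kind $i+1$ in $\h^{(i)}$. It also has kind $i+1$ in $\h^{(i+1)}$. Lemma \ref{pool}, applied in $\h^{(i)}$, shows that $\Data_=(x^{(i-1)},x^{(i)})$ and $\Data_=(x^{(i)},x^{(i)})$ survive. Starting from $y^{(0)} := y$, construct $u'$-guides $y^{(1)},\ldots,y^{(k-1)}$ in the same way.

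Both $x^{(k-1)}$ and $y^{(k-1)}$ have kind $k$ in the $u'$-good pool $\g$. Let $z$ be a $u'$-guide of kind $1$ in $\g$. By Lemma \ref{pool}, the statements
$$\Data_\rho(x^{(k-1)},z),\qquad \Data_=(y^{(k-1)},z),\qquad \Data_=(z,z)$$
survive. Applying (T1) to the sequences $x^{(i-1)},x^{(i)},\ldots,x^{(i)},z$ for $i=k-1,\ldots,1$ in turn, we find that $\Data_\rho(x,z)$ survives. Similarly $\Data_=(y,z)$ survives. Now apply (T2) to $x,z,\ldots,z,y$. The $\Same$ and $\Up$ premises used here survive by Lemma \ref{base}.
\end{proof}

To close the induction, it now suffices to find $E_j,E'_j$ obeying \eqref{dens} such that $(\mu,u)$ is successful whenever $\mu\notin E_j$ and $(\mu,u)\notin E'_j$.

Given $\h,a,u$, let $y$ be a random element of $\Omega_j$ which has kind $a$ in $\h$ and has $y_{j+1}=u$. Let $\alpha(\h,a)$ be the probability that $(y_{j-1},y_j)\in E'_{j-1}$, taken to be zero if $j=0$. This does not depend on $u$. Let $\beta(\h,a,u)$ be the probability that $y$ is not clean. The other ways for $y$ to fail to be $j$-sound involve only $y_0,\ldots,y_{j-1}$, and have total probability at most $1/30$ by \eqref{total}. The point of $y$ is uniformly distributed. So if $\alpha(\h,a)$ and $\beta(\h,a,u)$ are both at most $1/30$, then $S(\h,a,u)$ has density at least $9/10$.

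Consequently $\h$ is $u$-good unless one of the following happens for some $a$:
\begin{itemize}
\item[(a)] $\alpha(\h,a)>1/30$;
\item[(b)] $\beta(\h,a,u)>1/30$;
\item[(c)] $S(\h,a,u)$ has density at least $9/10$, but $h_a$ does not map it onto $P_j\times P_j$.
\end{itemize}
Take $\h$ and $u$ at random. The means of $\alpha$ and $\beta$ are $e'_{j-1}$ and $\nu_j$. By Markov's inequality, (a) has probability $O(e'_{j-1})$ and (b) has probability $O(\nu_j)$.

For (c), condition on $u$ and on the hashes other than $h_a$. This fixes $S := S(\h,a,u)$, which we may assume has density at least $9/10$. The values of a random affine map are uniform and pairwise independent. So the number of points of $S$ sent to a given element of $P_j\times P_j$ has mean $|S|/N_j^2\ge\frac9{10}N_j^3$, and its variance is at most its mean. By Chebyshev's inequality and a union bound over the $N_j^2$ elements, (c) has probability $O(1/N_j)$.

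Let $E_j$ be the set of $\mu$ such that, for at least a quarter of all $\g$, some hybrid of $\mu$ and $\g$ obeys (a). Let $E'_j$ be the set of $(\mu,u)$ such that, for at least a quarter of all $\g$, some hybrid obeys (b) or (c). If $\mu\notin E_j$ and $(\mu,u)\notin E'_j$, then $(\mu,u)$ is successful. When $\mu$ and $\g$ are random, each hybrid is a uniformly random pool, so Markov's inequality gives \eqref{dens} for $i=j$, with constants independent of $j$ and $m_0$. Lemma \ref{up} now gives $(*_{j+1})$, and Theorem \ref{rel} is proved. \qed

\section{The case of forests}\label{forests}

It remains to prove the first part of Theorem \ref{main}. The construction above stores information on pairs of vertices. A tree can only pass information through single vertices, and boundedly many bits per vertex will suffice to record it.

Let $H$ be a forest, and fix a colouring of $K_n$ which is $\eps$-far from $\FF$-free. Let ${\mathcal T}$ be the set of isomorphism classes of rooted trees with at most $|H|$ vertices and with edges coloured by $[r]$. A \emph{profile} is a subset of $[r]\times{\mathcal T}$. Let $R$ be the number of profiles, and put
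$$\zeta := \frac{\eps^2}{10R^2r|{\mathcal T}|}.$$
A profile $\Pi$ \emph{supports} a tree $T\in{\mathcal T}$ if $(i,T')\in\Pi$ whenever an edge of colour $i$ joins the root of $T$ to the root of a branch $T'$. In particular every profile supports the one-vertex tree.

Define the profile $\Pi_x$ of each vertex $x$ by induction on the size of $T$. We put $(i,T)$ in $\Pi_x$ if there are at least $\zeta n$ vertices $y$ such that $xy$ has colour $i$ and $\Pi_y$ supports $T$. If $\Pi_x$ supports a tree with $t$ vertices, then by induction this tree has at least $(\zeta n)^{t-1}$ colour-preserving homomorphisms sending the root to $x$.

Call a colour $i$ \emph{admissible} for two profiles $\Pi,\Pi'$ if $(i,T)\in\Pi$ whenever $\Pi'$ supports $T$, and $(i,T)\in\Pi'$ whenever $\Pi$ supports $T$. By construction, at most $r|{\mathcal T}|\zeta n^2=\eps^2n^2/10R^2$ edges have a colour which is not admissible for the profiles of their endpoints.

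Call a profile \emph{popular} if at least $\eps n/2R$ vertices have it. Fewer than $\eps n/2$ vertices have unpopular profiles. For large $n$, any two popular profiles, equal or not, are joined by at least $\eps^2n^2/9R^2$ edges, and so have an admissible colour.

Assign an arbitrary popular profile to each vertex whose own profile is unpopular, and let the other vertices keep theirs. Recolour each edge which is inadmissible for the assigned profiles with an admissible colour. This changes fewer than $\eps n^2$ edges, so the new colouring still has a copy of some pattern in $\FF$.

Root each component of this copy. All edges are now admissible, so by induction from the leaves, the profile assigned to each root supports its component. That profile is popular, and so belongs to at least $\zeta n$ vertices of the original colouring. Hence the pattern has at least $(\zeta n)^{|H|}$ homomorphisms into the original colouring. At most $|H|^2n^{|H|-1}$ of them fail to be injective, so for large $n$ there are at least $\frac12\zeta^{|H|}n^{|H|}$ copies. This finishes the proof of Theorem \ref{main}. \qed

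\end{document}
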